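\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Conjugacy in $\Out(F_n)$]{A quasi-polynomial algorithm for conjugacy in $\Out(F_n)$ by bounding the volume of invariant subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $n$, we solve the conjugacy problem in $\Out(F_n)$ and in $\Aut(F_n)$ in deterministic time quasi-polynomial in the length of the images of a basis. The algorithm writes down a short list of compressed automorphisms, which contains a conjugator whenever one exists.
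\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n\ge 2$. Two of its outer automorphisms are \emph{conjugate} if they differ by a change of basis, and the conjugacy problem asks for an algorithm that recognizes this. It is Question~27 of Bridson and Vogtmann \cite{BV}, and is still recorded as open in \cite{AGHW}. The difficulty lies with reducible elements. An invariant free factor need not have an invariant complement, so such an element is not determined by its irreducible pieces.

Many cases are known. Sela \cite{Sela} and Los \cite{Los} treated irreducible elements, Khramtsov \cite{Khr} those of finite order, Cohen--Lustig \cite{CL} and Krsti\'c--Lustig--Vogtmann \cite{KLV} those of linear growth, Dahmani \cite{Dah16} the atoroidal ones, and Feighn--Handel \cite{FH} the unipotent polynomially growing ones. Further classes appear in \cite{DT,Bar}, and rank three in \cite{DFMT}. Lustig outlined a general solution \cite{Lus}. Several of these algorithms pass through the isomorphism problem for relatively hyperbolic groups and come with no bound on running time.

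For mapping class groups one has Tao's linear bound on conjugator length \cite{Tao}. For $\Out(F_n)$, quantitative work has centered on reducibility. Following the ``list and check'' method of Koberda and Mangahas \cite{KM}, Clay, Mangahas and Pettet \cite{CMP} detect full irreducibility by bounding the volume of a periodic free factor. Kapovich, with an appendix by Bell, later gave a test that is polynomial in the length of the images of a basis \cite{Kap}.

In this article we carry list and check through to the full conjugacy problem. We bound the volumes of enough invariant subgroups to determine an automorphism. We then show that each of these subgroups, and finally a conjugator, is specified by so few bits that all possibilities can be tried in quasi-polynomial time.

\section{Statement of Results}

Fix a basis $\mathcal X$ of $F_n$, and put $\|\Phi\|=\sum_{x\in\mathcal X}|\Phi(x)|$ for $\Phi\in\Aut(F_n)$. A \emph{straight-line program} describes words by a sequence of instructions, each of which names a letter or multiplies two earlier words or their inverses. It describes an endomorphism by describing the images of $\mathcal X$.

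\begin{theorem}\label{thm:main}
For each $n$ there are a constant $C$ and an algorithm with the following property. Given $\Phi,\Phi'\in\Aut(F_n)$ with $\|\Phi\|,\|\Phi'\|\le L$, where $L\geq16$, it prints in time $\exp((\log L)^C)$ a list of straight-line programs. If the outer classes of $\Phi$ and $\Phi'$ are conjugate, then one entry describes an automorphism $\Psi$, its inverse, and an element $w$ such that
\[\Psi\Phi(x)=w\,\Phi'\Psi(x)\,w^{-1}\qquad\text{for all }x\in\mathcal X.\]
If $\Phi$ and $\Phi'$ are conjugate in $\Aut(F_n)$, there is such an entry with $w=1$.
\end{theorem}

\begin{theorem}\label{thm:alg}
For each $n$, the conjugacy problems in $\Out(F_n)$ and $\Aut(F_n)$ are solvable in deterministic time $\exp((\log L)^{C})$, for some $C=C(n)$. For inputs given as words of length $r$ in a finite generating set, they are solvable in time $\exp(r^{O(1)})$.
\end{theorem}

We do not compute $C(n)$, and we do not obtain polynomial time.

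To prove Theorem~\ref{thm:main}, we regard two conjugate automorphisms as two geometries on one mapping torus. We find splittings of this group that are short in every geometry (Sections~\ref{sec:vol} and~\ref{sec:split}), and cut along them until the monodromy has finite order. What remains is an equivariant Whitehead problem (Sections~\ref{sec:core} and~\ref{sec:cuts}) and a system of linear equations (Section~\ref{sec:proof}).

Reductions along canonical splittings are used in \cite{Dah16,DT}. The closest to ours is that of Andrew, Guerch, Horbez and Wade \cite{AGHW}, who also use transverse coverings and prove finiteness properties of centralizers. Lemma~\ref{lem:natural} is the main argument of \cite{CMP} in a form suited to listing. Section~\ref{sec:cuts} draws on the theory of minimum cuts \cite{DKL,Dun}; compare Cashen--Macura \cite{CM}. Lemma~\ref{lem:anchor} uses the graph of Goldstein and Turner \cite{GT}.

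\section{List and check algorithm}

Fix $n$ and $L$. A number is \emph{bounded}, \emph{tiny}, or \emph{small} if its absolute value is at most
\[C,\qquad (\log L)^C,\qquad\text{or}\qquad \exp((\log L)^C),\]
respectively, for a constant $C$ depending only on $n$. In each statement below, the constants in the conclusion depend on those in the hypothesis. All inductions have bounded depth. Note that a tiny power of a small number is small.

An object is \emph{listable} if it is printed in small time by an algorithm, depending only on $n$, that reads $\Phi$, $\Phi'$ and an advice string of tiny length. Thus a construction may make a tiny number of choices, each among a small number of options. The right choices may depend on an unknown conjugator.

\medskip\noindent\textbf{Process I.} Section~\ref{sec:proof} shows that, for conjugate inputs, a program for some $(\Psi,\Psi^{-1},w)$ is listable. We run that construction, with its time limit, on every advice string. The outputs form the \textbf{list} of Theorem~\ref{thm:main}.

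\medskip\noindent\textbf{Process II.} For each entry we \textbf{check} that the two endomorphisms are mutually inverse and satisfy the equations of Theorem~\ref{thm:main}. Equality in $F_n$ of words given by straight-line programs is decidable in polynomial time \cite{Loh,Sch}. The inputs are conjugate exactly when some entry passes, so wrong advice does no harm.

\medskip
A word of length $r$ has $\log L=O(r)$. Hence Theorem~\ref{thm:alg} follows from Theorem~\ref{thm:main}.

\section{Suspensions, Frames, and Paths}

A \emph{suspension} is a group $G$ with a homomorphism $\chi\colon G\to\BZ$, the \emph{height}, whose image has bounded index and whose kernel $F$ is free of bounded rank. The letter $t$ denotes an element of bounded positive height, and $\Per(t)$ is the group of elements of $F$ commuting with a power of $t$. A bounded power of $t$ fixes all its periodic points in $F\cup\partial F$ \cite{LL00}, and $\Per(t)$ has rank at most that of $F$ \cite{BH}. Stabilizers are written $G_v$ and $F_v$. A \emph{free splitting of $G$} is a nontrivial minimal $G$--tree on whose edges $F$ acts freely.

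A set of \emph{points} is a nonempty $G$--set $D$ on which $F$ acts freely with boundedly many orbits. A \emph{path} is an $F$--orbit of ordered pairs of points. Paths form a free groupoid $\Pi$, on which the elements of height $k$ induce an automorphism $\phi^k$. A \emph{symmetry} is an automorphism of $\Pi$ that fixes the objects and commutes with every $\phi^k$. A set of paths \emph{fills} if it lies in no proper free factor of $\Pi$.

A \emph{frame} is an $F$--invariant tree $T$ with vertex set $D$, such that elements of bounded height act on $D$ with small Lipschitz constant. By bounded cancellation, these elements preserve geodesics, convex hulls and projections up to small error. Points at small distance are \emph{close}, and the path between them is \emph{short}. We say $t$ is \emph{short at} $x$ if $tx$ is close to $x$. Two frames are \emph{equivalent} if they have the same close pairs.

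The frame $T_k$ is defined by $d_{T_k}(p,q)=d_T(gp,gq)$, where $\chi(g)=k$. It is equivalent to $T$ when $k$ is tiny, so we freely round $k$ to a multiple of a bounded number.

If $t$ is short at $x$, we may add an orbit $G/\langle t\rangle$ of points, attaching the base coset at $x$. We may also delete orbits. Neither operation changes closeness of the other points.

Whenever listability is discussed, the graph $T/F$ and the words describing $\phi$ are assumed listable. A path is \emph{visible} in $T$ if it is short and its word in $T/F$ is listable. Thus $u$ is visible in $T_k$ exactly when $\phi^ku$ is visible in $T$. A subgroup or subgroupoid of bounded rank is \emph{small} if its Stallings graph has small volume, and \emph{visible} if that graph is also listable. The same words apply to a subsuspension with its own set of points; a small one inherits a frame. We use without comment that membership, conjugacy of subgroups and intersections of cosets are computable in polynomial time from Stallings graphs.

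\begin{lemma}\label{lem:fold}\leavevmode
\begin{enumerate}
\item[(a)] If boundedly many short paths generate a subgroupoid, then each short path in it is a word of small length in them.
\item[(b)] A subgroupoid of bounded rank that is filled by a small set $W$ of short paths is small. It is visible if $W$ is bounded and visible.
\item[(c)] A small free factor of $\Pi$ has a complement with a short basis.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fold the graph spelled by the generators. Boundedly many folds lower the rank, and each has an obvious section. Between them are simplicial homotopy equivalences of small graphs of bounded rank. These have inverses with small Lipschitz constant, since in fixed rank $\|\Theta^{-1}\|$ is polynomially bounded in $\|\Theta\|$ \cite{AKB}.

Parts (b) and (c) follow Puder \cite{Pud}. In (b), the graph spelled by $W$ maps onto the Stallings graph. Traverse it edge by edge, keeping the part already seen embedded. An identification not forced by folding is needed only when the Euler characteristic of the image drops, hence boundedly often.

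In (c), extend the Stallings graph $Z_0$ to a graph homotopy equivalent to $T/F$, and fold. If $Z_0$ stays embedded we are done. Otherwise, just before it first fails to embed, a path of length at most two outside $Z_0$ joins two of its vertices. Adding this path gives a larger small free factor. Repeat boundedly often.
\end{proof}

\begin{lemma}\label{lem:chain}
Consider conditions on an automorphism of $\Pi$ of the forms ``it fixes a given path'' and ``it fixes a given tuple of loops up to conjugacy''. Any family of such conditions follows from a bounded subfamily.
\end{lemma}

\begin{proof}
Embed $\Pi$ in the free group on the edges of $T/F$ and one more letter $z$, which we keep fixed. Fixing $u$ amounts to fixing $(z,u)$ up to conjugacy. So the conditions define McCool groups, and strictly decreasing chains of these have bounded length \cite[Theorem~1.5]{GL}.
\end{proof}

A \emph{short splitting} is a $G$--tree $S$ with $S/F$ bounded, together with an equivariant family of small subsuspensions $(G_v,D_v)$ and $(G_\ep,D_\ep)$. We require $D_\ep=D_v\cap D_w$ for each edge $\ep=[v,w]$. For each point, the vertices $v$ with $D_v$ containing it must span a subtree of bounded diameter, possibly empty.

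The frames of the $D_v$ glue to a graph, which each $D_\ep$ separates. Lemma~\ref{lem:fold}(a) therefore gives:
\begin{itemize}
\item[($*$)] if $p\in D_v$ and $q\in D_w$ are close, then $[v,w]$ has small length, and for each of its edges $\ep$ some point of $D_\ep$ is close to $p$.
\end{itemize}
These points divide $(p,q)$ into \emph{syllables}. The syllables are visible if the path and the subsuspensions are.

\section{Short paths and the Guirardel Core}\label{sec:core}

In this section $V$ is an extension of a free group $F$ of bounded rank by a cyclic group of bounded order, acting on a set of points $D$. Let $W$ be a small $V$--invariant set of paths, and let $\cG$ be the graph on $D$ whose edges are the pairs in $W$. Let $\Lambda$ be the group of automorphisms of $(V,D)$ that agree on each component of $\cG$ with some element of $V$.

\begin{proposition}\label{prop:core}
Let $Z$ and $Z'$ be $V$--trees with equivariant maps from $D$. Suppose that $Z$ is proper with small quotient, that $Z'$ has finite edge stabilizers, and that $W$ fills and is short in both. Then some $\theta\in\Lambda$ takes $Z$--close pairs to $Z'$--close pairs. It is a product of elements of $\Lambda$ that preserve closeness in $Z$, and such elements generate $\Lambda$.
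\end{proposition}

\begin{proof}
Map $\cG$ equivariantly to the $1$--skeleton of $Z\times Z'$, with edges going to short paths. Call the edges in the image \emph{marked}. Add finitely many orbits of edges to make the image connected, and replace its fiber over each cell of $Z'$ by its convex hull in $Z$. This gives a contractible cocompact square complex, a version of Guirardel's core \cite{Gui05}. Its hyperplanes have finite stabilizers, so they are finite trees.

Collapse orbits of squares through unmarked free edges for as long as possible. Let $K$ be the union of the remaining squares and the image of $\cG$. The rest of the complex is a graph, so $K$ is contractible because $W$ fills.

Every leaf of a hyperplane of $K$ lies on a marked edge. So in $K/F$ the hyperplanes have a small number of leaves, and hence of branches. Glue the squares of $K/F$ along the unmarked edges lying in exactly two squares. We get a compact surface $\Sigma$ with small boundary, in which the hyperplanes form a small number of arcs.

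Call an interior vertex of $\Sigma$ \emph{singular} if in $K/F$ it is identified with another vertex or lies in the image of $\cG$. If there are $s$ of these, counting cells gives
\[\operatorname{Euler}(K/F)\le\operatorname{Euler}(\Sigma)-s/2+\text{small}.\]
The left side is bounded, and $\Sigma$ has a small number of components. So $s$ and $\operatorname{Euler}(\Sigma)$ are small.

Let $\bar\Sigma$ be the quotient of $\Sigma$ by $V/F$, with discs around singular vertices and cone points removed. It has small complexity, by Riemann--Hurwitz. The hyperplanes project to two systems $\mathcal A$, $\mathcal A'$ of disjoint arcs, and crossings with these measure length in $Z$ and $Z'$.

A homeomorphism of $\bar\Sigma$ fixing the boundary defines an element of $\Lambda$. Indeed, over the interior of $\bar\Sigma$ the stabilizers are locally constant, and they are central in their normalizers because $V/F$ is abelian. So the orbispace $K/V$ is a product there, and we may extend by the identity and lift to $K$.

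Extend $\mathcal A$ to a small arc system $\Delta$ cutting $\bar\Sigma$ into discs. This gives $K$ a new invariant cell structure with small quotient. After barycentric subdivision, $K$ collapses equivariantly to a tree containing $D$. Otherwise some union of $2$--cells would have no free edge; it would be a union of squares, contradicting finiteness of hyperplanes. The edges of this tree are short in $Z$. By Lemma~\ref{lem:fold}(a), $Z$--close points are close in it.

By \cite{MSTW}, two systems of at most $m$ disjoint arcs on a compact surface can be made to cross $O(m^4)$ times by a homeomorphism fixing the boundary. So some $\theta(\Delta)$ crosses $\mathcal A'$ a small number of times, and this $\theta$ is as required.

In the same way, $\theta$ preserves closeness in $Z$ whenever $\theta(\Delta)$ has small intersection with $\mathcal A$. Such classes generate the mapping class group. Indeed, the usual twists and crosscap slides have this property for a standard arc system, and \cite{MSTW} places that system with small intersection with $\Delta$. For the last assertion, take $Z'$ to be a translate of $Z$ under $\Lambda$.
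\end{proof}

\begin{corollary}\label{cor:closure}
Let $\Phi\in\Aut(F)$ have small norm, and let $W$ be a small set of short elements. Put $W_j=W\cup\dots\cup\Phi^jW$. For some bounded $j$, the set $W_j$ fills a $\Phi$--invariant subgroup $A$ of bounded rank with the following property. If $F$ acts on a tree with trivial edge stabilizers, and $W_j$ moves a vertex by small amounts, then so does a short basis of $A$.
\end{corollary}

\begin{proof}
The free factors filled by the $W_j$ stabilize after boundedly many steps at an invariant one. By Lemma~\ref{lem:fold} we may assume it is $F$.

Let $H_j$ be the subgroup fixed by all automorphisms that fix $W_j$. Its rank is at most that of $F$ \cite{DV}. By the chain condition, $H_j=H_{j+1}$ for some bounded $j$ for which $W_j$ fills. Then $\Phi H_j\le H_j$, which forces equality for a finitely generated subgroup \cite[Lemma~6.0.6]{BFH}. Let $A$ be the free factor of $H_j$ filled by the $W_i$ for large bounded $i$.

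Apply Proposition~\ref{prop:core} with $V=D=F$. The resulting $\theta$ fixes $W_j$, so it fixes $A$.
\end{proof}

\begin{corollary}\label{cor:time}
If a path $u$ is not $\phi$--periodic, and is short in both $T$ and $T_k$, then $k$ is small.
\end{corollary}

\begin{proof}
Rescale heights so that $\chi$ is onto, and extend $\phi$ to an automorphism $\Phi$ of the free group on the edges of $T/F$. Apply Corollary~\ref{cor:closure} to $\{u\}$ and the Cayley tree twisted by $\Phi^k$. Then $\Phi^k|_A$ has small norm, and so, by folding, small word length. But $\Phi|_A$ has infinite order. Stable word lengths of such elements of $\Aut(A)\le\Out(A*\BZ)$ are bounded away from zero \cite{Ali}.
\end{proof}

\section{Minimal cuts and periodic automorphisms}\label{sec:cuts}

Proposition~\ref{prop:core} produces short automorphisms, but there are exponentially many of those. We now list the ones we need.

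Let $W$ be a bounded set of paths with small multiplicities, and let $\cG$ be its graph. A \emph{cut} is a proper nonempty subset $\sigma\subset D$ left by finitely many edges of $T$. It is \emph{small} if these edges lie in a small subtree, and \emph{embedded} if it is nested with its $F$--translates. Its \emph{trace} is its limit set in $\partial F$. Its \emph{capacity} $\kappa(\sigma)$ is the number of edges of $\cG$ leaving it. We have
\[\kappa(\sigma\cap\tau)+\kappa(\sigma\cup\tau)\le\kappa(\sigma)+\kappa(\tau).\]
A cut is \emph{essential} if it and its complement are infinite, and \emph{minimal} if it has the least capacity $c$ among essential cuts. If the traces of two minimal cuts cross, the inequality shows that all four corners are minimal, with exactly $c/2$ edges between adjacent corners.

An embedded essential cut defines a free splitting of $F$, which depends only on its trace. If the cut is small, then cutting the edges of $T$ at its translates gives short generators for the vertex groupoids.

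A \emph{rose} is a Cayley tree of $F$ with an equivariant map from $D$ to its vertices. A cut is \emph{local} if it is a union of half-trees at one vertex and of points placed there. If a local cut separates the two directions labelled by a generator $e$, a Whitehead move substitutes it for the cut dual to $e$. The rose is \emph{reduced} if no such move lowers capacity.

\begin{lemma}\label{lem:local}
In a reduced rose, some minimal cut is local, and hence embedded.
\end{lemma}

\begin{proof}
Given $\sigma$, take a least subtree outside which every half-tree lies on one side of $\sigma$. Suppose it is not a vertex. Let $H$ be the half-tree beyond one of its terminal edges, labelled $e$. After complementing $\sigma$ if necessary, $\sigma$ contains the end in $H$ of the $e$--axis through this edge. The cut $\sigma\cap H$ is local, so $\kappa(\sigma\cap H)\ge\kappa(H)$. Hence $\kappa(\sigma\cup H)\le\kappa(\sigma)$, and $\sigma\cup H$ has a smaller subtree.

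If $\sigma$ separates the ends of an axis of a generator, we can choose $H$ so that $\sigma\cup H$ still does. By induction, such a cut has capacity at least that of the generator.

Now let $\sigma$ be minimal with the smallest subtree, and suppose it is not local. Then $\sigma\cup H$ is inessential, so $\sigma\setminus H$ differs from the complement of $H$ by a finite set. By the last paragraph $\kappa(\sigma\setminus H)\ge\kappa(H)$. Hence $\kappa(H\setminus\sigma)\le\kappa(\sigma)$, and $H\setminus\sigma$ is local and essential.
\end{proof}

\begin{lemma}\label{lem:cuts}
Suppose $F\neq1$, and $W$ is visible and fills. Then there is a small embedded minimal cut, and the trace of every such cut is listable up to translation.
\end{lemma}

\begin{proof}
Every cut has positive capacity, since otherwise Lemma~\ref{lem:local} or a finite component of $\cG$ would contradict filling. Apply Proposition~\ref{prop:core} to the splitting dual to an embedded minimal cut. It gives a minimal cut left by fewer than $M$ edges of $T$, with $M$ small.

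Replace $W$ by $M$ copies of itself together with the edges of $T$, and apply Whitehead moves until the rose is reduced. The total capacity is small and decreases. So this takes small time, and the edges of $T$ stay short. Lemma~\ref{lem:local} gives a small listable embedded cut, which by the choice of $M$ is minimal for $W$.

Repeat this in the vertex groupoids, using the syllables of $W$, for as long as they have essential cuts of capacity $c$. (The syllables, though not bounded in number, are computed together.) After boundedly many rounds we have a tree $R$ dual to nested minimal cuts. Any minimal cut can be uncrossed with the half-trees at a vertex $v$ of $R$ without changing its trace on $\partial F_v$. So no minimal cut divides $\partial F_v$.

Let $\sigma$ be small, embedded and minimal; crossing will refer to traces. It cannot cross three disjoint minimal cuts, as each would contain $c/2$ of the edges leaving $\sigma$. So the edges of $R$ crossed by $\sigma$ form a segment. For the same reason, the translates of $\sigma$ crossing a given edge are linearly ordered by inclusion. Their number is small.

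Let $v$ be a vertex of this segment or, if no edge is crossed, a vertex at which $\sigma$ divides no direction. The \emph{piece} of $\sigma$ at $v$ records which directions and points at $v$ lie inside $\sigma$, lie outside, or are crossed. If $F_v=1$, there are boundedly many possible pieces.

Otherwise, after complementing, finitely many lie inside. As $\sigma$ is embedded, there is at most one from each $F_v$--orbit. Together with the crossed directions they form a minimal cut, by uncrossing, and so they are connected through syllables of $W$. Thus each piece is listable.

Along the linear order at an edge, the pieces at either endpoint vary monotonically. So boundedly many occur, each on an interval. Translates with the same piece between two edges are matched in order of inclusion. Hence the pieces and the lengths of these intervals determine the trace of $\sigma$, as normal coordinates determine an arc.
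\end{proof}

\begin{proposition}\label{prop:list}
Let $T$ and $T'$ be equivalent $F$--invariant trees on $D$. If a bounded filling set $W$ is visible in both, then the edges of $T$ are visible in $T'$.
\end{proposition}

\begin{proof}
We induct on the rank, rank zero being trivial. Each component of $\cG$ carries a nontrivial loop that is visible in both trees. If the change of basis of $F$ is known up to conjugation, this loop determines the position of the component up to a small power of its root. This settles rank one, and in general it suffices to find the change of basis.

Choose boundedly many visible loops of $\cG$ that are not simultaneously elliptic in any free splitting. Base each at its own new orbit of points. By Lemma~\ref{lem:cuts}, they have a small embedded minimal cut whose trace is listable in both trees. Their syllables in the dual splitting are visible in both trees and fill the vertex groupoids, as does a bounded subset of them. Apply induction to these groupoids.
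\end{proof}

Call $(G,D)$ \emph{periodic} if some central element $z$ of bounded positive height acts trivially on $D$.

\begin{proposition}\label{prop:periodic}
Let $(G,D)$ be periodic, and let $W$ be a bounded set visible in frames $T$ and $T'$. Let $\cH$ be the free factor filled by the $\phi$--translates of $W$. Then some symmetry fixing $W$ takes the edges of $T$ to paths visible in $T'$. The group of symmetries fixing $W$ is generated by those that are trivial on $\cH$ and those that take the edges of $T$ to paths visible in $T$.
\end{proposition}

\begin{proof}
Put $V=G/\langle z\rangle$. We first build a proper $V$--tree $Z\supset D$ with small quotient and a short listable equivalence to $T$, in which a subforest $Z_0$ carries $\cH$. This is clear in ranks zero and one.

In higher rank, consider the connected graph formed by the $V$--translates of $T$ and $M$ copies of those of $W$. By Dunwoody's theorem \cite{Dun,Kro}, it has a minimal cut nested with all its $V$--translates. Both sides of this cut are connected, and the cycles of the graph are generated by short ones. So the cut is small, and its trace is listable by Lemma~\ref{lem:cuts}. If the groups of $\cH$ form a proper free factor system, Lemma~\ref{lem:fold}(c) shows that for suitable small $M$ the cut misses $W$. Apply induction to the vertex groups. Then attach each edge and each point at a nearby fixed point of its finite stabilizer, coning off the finite components of $\cH$. Build $Z'\supset Z_0'$ from $T'$ in the same way.

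Apply Proposition~\ref{prop:core} to the components of $Z_0$ and $Z_0'$. An element of $\Lambda$ gives a symmetry of $\cH$ that fixes $W$ and extends to $\Pi$, provided that it preserves $V\to V/F$, acts on each component of $\cG$ as an element of $F$, and preserves each component of each fixed set in $Z_0/F$. These are conditions of bounded index. By Schreier's lemma, the group of extendable symmetries has short generators and short coset representatives. So it also contains an element taking the $T$--short paths of $\cH$ to $T'$--short paths. This element and these generators are listable, by Proposition~\ref{prop:list}.

To extend one of them, realize it by a short equivariant map $Z_0\to Z'_0$ (with $Z'=Z$ for a generator). Reattach the other edges of $Z$ along this map. We obtain a graph equivariantly homotopy equivalent to $Z'/F$ relative to $Z_0'/F$. There are boundedly many homeomorphism types of such pairs, and we fix one equivalence for each. It sends natural edges to bounded products of natural edges, so it is short and listable.
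\end{proof}

\section{Subgroups and volume bounds}\label{sec:vol}

Let $H$ be a subsuspension with kernel $A$ and points $E\subset D$. We allow $E=\emptyset$ if $A$ is noncyclic. The branch points and the points of $E$ cut the hull of $E\cup\partial A$ into \emph{natural edges}. There are boundedly many modulo $A$, and each defines a partition of $E\cup\partial A$.

\begin{lemma}[cf.\ \cite{CMP}]\label{lem:natural}
A natural edge $e$ is visible, or else the $H$--translates of its partition are nested and form boundedly many $A$--orbits. In the second case, an element $t$ fixing the partition is short at the endpoints of $e$. Moreover, if $e$ is sufficiently long, all the translates come from long natural edges.
\end{lemma}

\begin{proof}
Let $g$ generate $H$ modulo $A$. Suppose $e$ crosses an $A$--translate of $g^je$, with $j$ bounded. That partition is induced by an edge of $g^jT$, whose cut is small and listable in $T$. Edges of $T$ leaving this cut occur on both sides of $e$. So $e$ lies in their hull, and is visible.

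Otherwise the $A$--orbits of $e,ge,\dots,g^je$ are pairwise nested. For large bounded $j$, two of them must coincide. The last assertions hold because $e$ is the bridge between the hulls of the two parts.
\end{proof}

\begin{lemma}\label{lem:free}
Suppose $F$ has rank at least two, and $G$ acts trivially on $H_1(F;\BZ/3)$. If $G$ has a free splitting, then it has a short one.
\end{lemma}

\begin{proof}
Periodic free factors are invariant \cite{HM}, and hence so are periodic one-edge free splittings. Choose such a splitting whose vertex groups have least total volume. Let $t$ fix an edge, with vertex groups $A$ and $A'$.

If the minimal subtrees of $A$ and $A'$ in $T$ are disjoint, then their Stallings graphs survive folding and embed in $T/F$, and we are done. Otherwise $t$ coarsely preserves their finite intersection, so it is short at a point there. Use this as the point of the edge.

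Suppose a vertex groupoid had a long natural edge. By Lemma~\ref{lem:natural} it would refine the splitting. Deleting it from the graph of the refinement would give a periodic one-edge splitting of smaller volume.
\end{proof}

Suppose now that $F$ has rank at least two and that $G$ has no free splitting. Relative to a maximal proper invariant free factor system there is a train track \cite{BH,FM,Lym}. This is a free splitting $S$ of $F$ with boundedly many edge orbits, together with maps $f_g\colon S\to S$ for $\chi(g)\ge0$. They extend the action of $F$, satisfy $f_gf_{g'}=f_{gg'}$, and stretch edges over legal paths by $\lambda^{\chi(g)}$. The transition matrix is irreducible, and $\lambda>1$ as $G$ does not split. So $\lambda$ is small, a bounded power of it exceeds $2$, and ratios of edge lengths are small.

There is a map $h\colon S\to Y$ to the limit tree, on which $G$ acts by homotheties. It is isometric on legal paths, with cancellation bounded by the volume of $S/F$. Arc stabilizers in $Y$ are trivial, point stabilizers have smaller rank than $F$, and there are boundedly many orbits of directions at branch points \cite{GaL,GJLL}. Each $t$ has a unique fixed point in the completion of $Y$. A \emph{leaf} is a line of $S$ whose finite subpaths all occur in paths $f_g(e)$; we also realize it in $T$.

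\begin{proposition}\label{prop:track}
After translating $S$ by a power of $\phi$, there is an $F$--equivariant choice of points $x_e$, one for each edge of $S$, such that:
\begin{enumerate}
\item[(i)] $x_e$ lies in $T$ on every leaf through $e$;
\item[(ii)] if $\chi(g)$ is bounded and $f_g(e)\supset e'$, then $gx_e$ is close to $x_{e'}$;
\item[(iii)] for each vertex $v$, the hull of $\{x_e:e\ni v\}$ is small modulo $F_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $O_j(e)$ be the set of points lying in $T_j$ on all leaves through $e$. It is finite, because leaves are recurrent and not periodic. Bounded cancellation bounds each of $|O_j(e)|+1$ and $|O_{j+k}(e)|+1$ by a small multiple of the other when $k$ is tiny. Also,
\[f_g(e)\supset e'\quad\Longrightarrow\quad gO_{j+\chi(g)}(e)\supset O_j(e').\]

Fix an edge $e_0$. For $\chi(g)$ in a suitable arithmetic progression, $f_g(e_0)$ contains exponentially many translates of $e_0$. So, once nonempty, $O_j(e_0)$ grows exponentially. Hence there is a least $j$ for which it is nonempty, and it is small then. After a further tiny time it is large enough to stay nonempty for any prescribed bounded number of steps. By irreducibility we reach a time at which every $O_j(e)$ is nonempty and small. Translate so that this time is $0$, and choose $x_e\in O_0(e)$. Then (i) and (ii) hold.

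If $F_v=1$, the turns taken by leaves connect the directions at $v$. Otherwise, blowing up $v$ would exhibit a larger proper invariant free factor system. These turns are taken at bounded height, so (ii) gives (iii).

The vertices with $F_v\ne1$ are permuted by $G$, and so are their periodic directions. By (ii) we may regard these directions as points, placed at the $x_e$; every other direction at $v$ is close to one of them. If (iii) failed, Lemma~\ref{lem:natural} would give a $G$--orbit of long natural edges along which to blow up $S$. Consecutive edges in the image of an edge have close points, so that image crosses no new edge. Collapsing the old edges would then give a free splitting of $G$.
\end{proof}

By Lemma~\ref{lem:fold}(a), $T$ is equivalent to the tree obtained from $S$ by blowing up each vertex to the hull in (iii). By (ii), the path $f_g(e)$ is short in $T$ when $\chi(g)$ is tiny. Let $m(T)$ be the volume of this translate of $S$, measured in $Y$. Then $m(T_k)=\lambda^{-k}m(T)$.

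\begin{lemma}\label{lem:gap}
Suppose $t_1$ and $t_2$ are short at the same point, and have distinct fixed points $y_1,y_2$ in the completion of $Y$. Then $d(y_1,y_2)$ is within a small factor of $m(T)$.
\end{lemma}

\begin{proof}
The upper bound holds because the $t_i$ expand by a definite factor. For the lower bound, take powers so that the heights agree. Apply Corollary~\ref{cor:closure} to $u=t_1t_2^{-1}$ and conjugation by $t_1$. The group $A$ is nontrivial and normalized by both $t_i$, so it fixes no point of $Y$.

Being invariant, $A$ therefore has arbitrarily long legal segments in its minimal subtree in $S$. The quotient of that subtree is small, so some $f_g(e)$ of tiny height crosses an oriented edge of it twice. This gives $a\in A$ with legal axis, whose conjugacy class is short in $T$.

Let $S'$ be the translate of $S$ of volume $\lambda^{-k}m(T)$, where $k\ge0$ is chosen so that this is about $d(y_1,y_2)$. The elements of $W_j$ and their pairwise products have a small number of illegal turns in $S$, and hence in $S'$. Their lengths in $Y$ are small multiples of $d(y_1,y_2)$. So they have small combinatorial translation length in $S'$, and $W_j$ moves some vertex of $S'$ by small amounts. By Corollary~\ref{cor:closure}, $a$ has small translation length in $S'$. Since $a$ is legal, $\lambda^k$ is small.
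\end{proof}

We return to an arbitrary suspension. If $F\neq1$, a subgroup of bounded index containing $F$ has either a short free splitting or a train track as in Proposition~\ref{prop:track}. (In rank one, use the centralizer of $F$ and a point stabilizer.) We denote either tree by $S$.

\begin{lemma}\label{lem:strip}
Let $u_0,\dots,u_k$ be paths with $\phi^i(u_j)=a_ju_{j+1}b_j$, where $i>0$ is bounded and $a_j,b_j,u_0,u_k$ are short. Then each $u_j$ has length at most a small multiple of $(k+1)^C$, with $C$ bounded.
\end{lemma}

\begin{proof}
We induct on the rank, keeping only those $j$ divisible by a suitable bounded number. In a splitting, the $S$--length of $u_j$ changes by a small amount at each step. In a train track, the number of illegal turns increases by at most a small amount at each step. Legal segments have small length, as a long one would persist to $u_k$. In both cases the $S$--length is at most a small multiple of $k+1$.

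Project the paths to the successive images of the hull of a vertex of $S$. The projections satisfy the hypothesis in a suspension of smaller rank, so induction bounds the rest of the length.
\end{proof}

\begin{proposition}\label{prop:short}
If $t$ is short at $x$ and $x'$, then $[x,x']$ lies in a small neighborhood of $\Per(t)x$. In particular $\Per(t)$ is small.
\end{proposition}

\begin{proof}
We induct on the rank, and may replace $t$ by a bounded power. So assume that $t$ centralizes $\Per(t)$ and acts on $S$.

\emph{Suppose $S$ is a splitting.} If $t$ is elliptic, then $x$ and $x'$ are close to the hulls of fixed vertices. Also $t$ is short at the points of the fixed edges between them, and these edges lie in boundedly many $\Per(t)$--orbits. Apply induction at each vertex on the way.

If $t$ is hyperbolic, then by ($*$) we may assume that $x$ is the point of an edge of its axis and that $x'=t^kx$. If the path $(x,tx)$ is not periodic, then $k$ is small by Corollary~\ref{cor:time}, and $[x,x']$ is short by Lemma~\ref{lem:strip}. If it is periodic, some $t'$ fixes both $x$ and $tx$, and so commutes with $t$. Then $t^at'^{-b}\in\Per(t)$ takes $x$ to $t^ax$, for some bounded $a,b>0$, and we are done.

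\emph{Suppose $S$ is a train track.} Write $f=f_t$, and let $y$ be the fixed point of $t$. Call $z\in S$ \emph{special} if it is a vertex or an endpoint of a periodic Nielsen path.

Near each point of $T$ over a special $z$, some element of bounded positive height fixing $h(z)$ is short. For vertices this follows from Proposition~\ref{prop:track}. Otherwise $h(z)$ is a branch point, so an element of bounded height fixes a direction there along a periodic leaf through $z$. A bounded power fixes both ends of that leaf, and hence fixes $z$.

Periodic special points with the same image in $Y$ are connected by indivisible periodic Nielsen paths \cite[Lemma~4.2.6]{BFH}. Each such path consists of initial segments of two eigenrays, of small length, so it is short in $T$. Thus, if $y$ is the image of a special point, its stabilizer is a small subsuspension of smaller rank, whose hull passes near all special points over $y$. The element $t$ is short at the projections of $x$ and $x'$ to this hull, and induction applies between them.

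It therefore suffices to show that $[x,x']$ is short when its image $I\subset S$ contains no special point over $y$.

The tightened path $f(I)$ agrees with $I$ outside two ends of small length. Considering the longest legal segment of $I$, we see that all legal segments have small length. Counting illegal turns on either side of a point of $I$, we see that $f$ moves it a small distance.

Let $K$ be greatest such that $z,f(z),\dots,f^K(z)\in I$ for some special $z$. By Lemma~\ref{lem:strip}, the segment $[x,x']$ meets each vertex hull in length at most a small multiple of $(K+1)^C$. So Lemma~\ref{lem:gap}, with $L+K$ in place of $L$, applies to the distinct points $h(z)$ and $th(z)$. Their distance is at most a small multiple of $\lambda^{-K}m(T)$. Hence $K\le(\log(L+K))^{C'}$, so $K$ is tiny. It remains to show that $I$ has a small number of illegal turns.

Apart from a small number of exceptions, $f$ carries maximal legal segments of $I$ injectively to maximal legal segments of $I$, preserving adjacency. So, given a small number $M$, if $I$ has too many illegal turns then some adjacent pair remains adjacent for $M$ steps. Choose edges $a_j$, $b_j$ in the two segments at time $j$, with $f(a_j)\supset a_{j+1}$ and $f(b_j)\supset b_{j+1}$.

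No vertex survives more than $K$ steps. So for $j>K$ each of the two segments lies in the $f^{K+1}$--image of an edge. There are boundedly many orbits of illegal turns, so the paths $[a_j,b_j]$ lie in a small number of $F$--orbits, independently of $M$.

For $M$ large, we thus have $g[a_i,b_i]=[a_j,b_j]$ with $g\in F$ and $j-i>K$. Then $g^{-1}f^{j-i}$ has fixed points in $a_i$ and $b_i$ that follow the chosen edges. These points are special and stay in $I$ for more than $K$ steps, a contradiction.
\end{proof}

An \emph{anchor} of $t$ is a point fixed by a bounded power of $t$, or the minimal subtree of a nontrivial finitely generated subgroup of $F$ normalized by such a power.

\begin{lemma}\label{lem:anchor}
Suppose $t$ has an anchor that is a point, or two anchors with finite intersection. Then there is a small connected subgraph $\Omega\subset T/\Per(t)$ that carries $\Per(t)$, meets every anchor, and contains the image of the bridge between any two disjoint anchors. It is listable, together with a bounded power of $t$. In particular, every embedded path in $\Omega$ is visible.
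\end{lemma}

\begin{proof}
Replace $t$ by a bounded power fixing all its periodic elements, ends and points. From each vertex $x\ne tx$, direct the first edge of $[x,tx]$. A \emph{source} is a fixed vertex, or an edge directed from neither endpoint. A source edge $[x,x']$ lies in $[tx,tx']$. So $t$ is short at its sources, and the pairs $(t,\text{source})$ of a given height form a small listable set modulo $F$.

A vertex of $T/\Per(t)$ is determined by the path $(x,tx)$. We can therefore follow the arrows from all sources for a small number of steps, and take $\Omega$ to be the resulting graph.

Each anchor that is not a point has an end along which infinitely many edges are not directed inward. If its subgroup meets $\Per(t)$ nontrivially, take a suitable end of an axis. Otherwise it has an attracting fixed end, since forward orbits converge and their limits are then attracting \cite{LL08,GJLL}. Two such ends are separated by a source, so there is a source $x_0$.

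On a geodesic from $x_0$ to such an end, or to a fixed point, every edge is reached from a source by following arrows along that geodesic. The element $t$ is short at the sources and at the projection of $x_0$ to each anchor. By Proposition~\ref{prop:short}, a segment between such points visits a small number of vertices of $T/\Per(t)$. So a small number of steps suffices. Finally, $\Omega$ has bounded rank, so boundedly many embedded paths join any two of its vertices.
\end{proof}

\section{Splittings visible in every frame}\label{sec:split}

\begin{proposition}\label{prop:rigid}
Suppose $F$ has rank at least two and $G$ has no free splitting. There is a subgroup $A$ of bounded rank with the following properties.
\begin{enumerate}
\item[(i)] Let $Y_A$ be the closure of the minimal subtree of $A$ in $Y$. Its stabilizer in $F$ is $A$, distinct $G$--translates share at most a point, and the image of each edge of $S$ lies in one translate.
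\item[(ii)] For any frames $T$ and $T'$, there is $k$ such that some basis of $A$ is visible in both $T$ and $T'_k$, at suitable base points.
\end{enumerate}
\end{proposition}

\begin{proof}
The transition matrix permutes its primitive blocks cyclically. Choose representatives $e_1,\dots,e_r$ of the edge orbits of one block, all lying in one path $Q_0=f_g(e)$ of bounded height. Choose $t$ of least height preserving the blocks, such that $f_t(e_1)$ contains some $e_i$. Put $Q=Q_0\cup f_t(Q_0)$, and let $W$ be the set of $a\in F$ with some $ae_i\subset Q$.

By Proposition~\ref{prop:track}, $W$ and $t$ are short at $x_{e_1}$ in a suitable translate of any frame. Let $A$ be given by Corollary~\ref{cor:closure} for conjugation by $t$. Its construction does not depend on the frame.

Put $P=A\{e_1,\dots,e_r\}=AQ$, so that $f_t(P)\subset P$. The component of $P$ containing $Q$ is $f_t$--invariant. Its stabilizer is a free factor of $A$ containing every $W_j$, so $P$ is connected. The translates $aP$, for $a\in F/A$, share no edges. The set $h(P)$ lies within finite distance of $Y_A$, and is mapped into itself by the expansion $t$. So its closure is $Y_A$. Every edge of $S$ occurs in some $f_g(P)$, which gives the covering.

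Suppose $gh(P)$ and $g'h(P)$ share an arc. We may assume $g$ and $g'$ have positive height. For $g''$ of large height, $f_{g''g}(P)$ and $f_{g''g'}(P)$ contain long legal segments with the same image in $Y$. So they share an edge, which we can take in our block. Writing $g''g=at^i$ and $g''g'=a't^{i'}$ with $a,a'\in F$, we get $aA=a'A$. This proves (i).

Each element of $W$ is a bounded product of short segments of leaves in $T$, and these segments are listable. Indeed, some word of length at most two in a short basis has $Y$--length within a small factor of $m(T)$, because a short legal loop does. After tiny time its iterate contains the required $f_g(e)$ with long margins. Its axis in $T$ then contains the segment.

A bounded subset of $W_j$ fills $A$, so $A$ is visible by Lemma~\ref{lem:fold}(b). By Corollary~\ref{cor:closure}, the two translated frames are equivalent on $A$. Now (ii) follows from Proposition~\ref{prop:list}, after conjugating by a power of $t$.
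\end{proof}

Call $t$ \emph{generic on} a subgroup it normalizes if that subgroup meets $\Per(t)$ trivially, and any two of its nontrivial finitely generated subgroups normalized by a power of $t$ intersect nontrivially. We use $G$--trees of three kinds, each with bounded quotient by $F$.

\smallskip\noindent\textbf{Kind L.} The tree is bipartite. Each white $G_v$ has a central element $z_v$ of bounded height, with $F_v=\Per(z_v)$, and distinct white vertices have incommensurable $z_v$. The black groups $F_b$ are distinct maximal cyclic subgroups, equal to the incident $F_\ep$. When $\phi$ grows at most linearly and $F\ne1$, the canonical Dehn twist tree is of this kind \cite{CL,KLV,AM,DT}. It may be a single vertex, as it is by convention for $F=1$.

\smallskip\noindent\textbf{Kind E.} The tree is bipartite, with one $G$--orbit of black vertices. A black $G_b$ is the stabilizer of $Y_A$, for a subsuspension with no free splitting. The edges at $b$ correspond equivariantly to distinct points of the completion of $Y_A$. The white groups have smaller rank than $F$.

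\smallskip\noindent\textbf{Kind N.} The tree is a free splitting with oriented edges. If $t$ fixes an edge with terminal vertex $v$, then no other edge at $v$ is $t$--periodic, and $t$ is generic on $F_v$. We call all vertices white.

\smallskip
In every kind, segments of length six have trivial stabilizer in $G$. In kinds L and E we may add leaves so that a given elliptic $t$ has a power central in, respectively lies in, a white vertex group. For L, attach a white leaf along the cyclic group $\Per(t)$, creating its black vertex if necessary. For E, attach one at the fixed point of $t$.

In kinds E and N the periodic subtree of such a $t$ is then a star, with a white \emph{center} $v$. In kind N the center is the initial vertex of its edges. We have $\Per(t)\le F_v$.

\begin{lemma}\label{lem:kinds}
Every suspension acts on a tree of one of these kinds.
\end{lemma}

\begin{proof}
We make two observations. First, an element $t$ that is hyperbolic in such a tree is generic on $F$. Indeed $\Per(t)=1$ by acylindricity. The minimal subtree of each subgroup in question contains the axis. So its limit set contains the unique point of $\partial F$ determined by an end of the axis \cite{Dah03}. Finitely generated subgroups with a common limit point intersect nontrivially.

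Second, suppose $v$ is the only $t$--periodic point of a free splitting. Then a nontrivial finitely generated subgroup normalized by a power of $t$ meets $F_v$ nontrivially. Otherwise $v$ would have finite valence in its minimal subtree, and some edge would be periodic. So if $t$ is generic on $F_v$, it is generic on $F$.

Now induct on the rank, assuming that $\phi$ grows faster than linearly. If $G$ has no free splitting, take the skeleton of the transverse covering in Proposition~\ref{prop:rigid}. This is a tree \cite{Gui04}, and it is of kind E.

Otherwise let $R$ be a free splitting, and let $S_v$ be trees for its vertex groups. Suppose the stabilizer $\langle t\rangle$ of an edge at $v$ is hyperbolic in $S_v$. Finitely many edges at $v$ are $t$--periodic. Fold their initial thirds together equivariantly, and collapse all other edges. By the two observations the result is of kind N.

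So suppose all incident edge groups are elliptic. If every $S_v$ were of kind L, each syllable would grow at most linearly, and so would $\phi$. Hence some $S_v$ is of kind E or N. Blow up the orbit of $v$ to $S_v$, attach each incident edge at the center for its stabilizer, and collapse the edges of $R$.

Kind N is preserved, by the second observation. In kind E, the white groups are point stabilizers in the tree obtained by blowing up each black vertex to the completion of $Y_A$. That tree has trivial arc stabilizers, so these groups have smaller rank than $F$ \cite{GaL}.
\end{proof}

Given $(G,D)$, let $S$ be a minimal such tree, with leaves added for the elliptic point stabilizers. Each point with elliptic stabilizer is thereby assigned to a white vertex. The other points are \emph{hyperbolic}.

\begin{proposition}\label{prop:visible}
Let $T$ and $T'$ be frames. After adding points, $S$ is a short splitting in both, with the same visible subsuspensions. In kinds E and L, each black groupoid has a basis visible in both $T$ and $T'_k$, for some $k$. In kind L we may take $k=0$.
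\end{proposition}

\begin{proof}
We first show that the vertex groups are visible in any frame. In kind L, Lemma~\ref{lem:anchor} gives the white groups, and the black groups are intersections of these. In kind E, a subsuspension with no free splitting is visible by Lemma~\ref{lem:natural}. So the black groups are visible by Proposition~\ref{prop:rigid}.

Let $F_v$ be a noncyclic white group in kind E or N, and let $e$ be a natural edge of its hull. By Lemma~\ref{lem:natural}, we may assume that $e$ is an edge of a free splitting of $G_v$, fixed by some $t$.

Each side of $e$ contains an anchor of $t$. If the side has a $t$--periodic vertex with nontrivial group, use that; its period is bounded because it has a periodic end. Otherwise the whole half-tree is periodic, and we use any axis in it. So $t$ is not generic on $F_v$. Hence $v$ is the center for $t$, and $\Per(t)\le F_v$. Therefore $e$ embeds in $T/\Per(t)$, and it is visible by Lemma~\ref{lem:anchor}.

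A cyclic white group either contains with finite index the intersection of two adjacent black groups, or equals $\Per(t)$ for some $t$ as in Lemma~\ref{lem:anchor}.

Next come the relative positions. When two hulls meet, their relative position is given by a vertex in each Stallings graph. When $F_\ep=1$, the hulls and points on the two sides of $\ep$ are anchors of $G_\ep$, and Lemma~\ref{lem:anchor} supplies the bridges. The same lemma joins each point to the hull of the white group to which it is assigned. The remaining generator of each $G_v$ or $G_\ep$ is computed from its effect on these subgroups and points. We add an orbit of points for each edge, using an element of $G_\ep$ that is short near both adjacent hulls. Then all the subsuspensions are visible.

It remains to make the same choices in both frames. In kind N, use the generator of $G_\ep$, so that $D_\ep$ is one point. In kind E, choose the points in $T$ and transport them to $T'_k$ by Proposition~\ref{prop:rigid}(ii). Lemma~\ref{lem:anchor} locates them relative to the white groups.

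In kind L, use $z_v$, which is short along the whole axis of $F_b$. Choose base points on this axis in $T$ and $T'$. If an element of $G_b$ of bounded height reverses the axis, fix one and choose both base points where it is short. An element of bounded height preserving the orientation has a bounded power of the form $z_v^ic^j$, where $F_b=\langle c\rangle$. In either frame it is short exactly when $j$ is small. So placing the points at the two base points gives equivalent frames on $D_b$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Different vertex groups may be short in $T'$ at very different times. The induction therefore needs a statement that records these times.

\begin{theorem}\label{thm:marks}
Consider a bounded family of suspensions with points, each with frames $T$ and $T'$. Suppose we are given a bounded set of paths, called \emph{marks}, divided into classes. Suppose each mark $u$ is visible in $T$ and in $T'_{k_u}$, and that $k_u-k_{u'}$ is small within each class. Let $N$ be bounded.

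Then there are a symmetry $\alpha$ of the family and, for each class, a multiple $s$ of $N$, such that:
\begin{enumerate}
\item[(i)] for each mark $u$ in the class, $\alpha(u)=\phi^s(u)$ and $s-k_u$ is small;
\item[(ii)] there are listable straight-line programs expressing the $\alpha$--images of the edges of $T$ in $T'$, and the $\alpha^{-1}$--images of the edges of $T'$ in $T$.
\end{enumerate}
\end{theorem}

The integers $k_u$ may be huge; the algorithm sees only small differences between them. We may add points and marks, and merge classes whose times differ by a small amount. By Lemma~\ref{lem:chain}, applied to $\phi^{-s}\alpha$, any set of marks in one class can be replaced by a bounded subset.

\begin{proof}
Take a member of the family, with its tree $S$ and integer $k$ from Proposition~\ref{prop:visible}.

\emph{Step 1: black vertices in kind E.} Let $\ep\ne\ep'$ be edges at a black vertex. Suppose $(p,q)\in D_\ep\times D_{\ep'}$ is short in $T$, and $(p',q')\in D_\ep\times D_{\ep'}$ is short in $T'_j$. We claim that $j-k$ is tiny, and that $p,q$ are close to $p',q'$.

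On the black groupoid, $T'_j$ is equivalent to $T_{j-k}$. By Lemma~\ref{lem:gap}, the distance between the points of the completion of $Y_A$ given by $\ep$ and $\ep'$ is comparable both to $m(T)$ and to $\lambda^{k-j}m(T)$. So $j-k$ is tiny.

The groups $F_\ep$ and $F_{\ep'}$ are small and intersect trivially, so their hulls overlap in a set of small diameter. This gives closeness. If the two pairs are visible, then intersecting cosets makes $(p,p')$ and $(q,q')$ visible.

\emph{Step 2: hyperbolic points.} Let $d$ be hyperbolic. The stabilizer of its axis is a cyclic group $\langle t\rangle$ with $\Per(t)=1$. Boundedly many points have this axis, and Lemma~\ref{lem:anchor} joins them by visible paths. So $t$ is short at $d$.

Say that an edge $\ep$ of the axis is \emph{near}, in a given frame, if $D_\ep$ has a point close to $d$. Applying ($*$) to a close pair $(q,tq)$ shows that near edges exist. By ($*$) again, any two are at small distance, and every edge within boundedly many periods of a near edge is near.

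Let $u=(d,d')$ be a mark, where $d'$ does not have the same axis. We claim that some edge $\ep(u)$, depending only on $u$, is near in every frame in which $u$ is short. If $d'$ is assigned to a vertex, or has an axis disjoint from ours, take an edge at the projection of that vertex or axis, and apply ($*$). If the axes overlap, acylindricity bounds the overlap by the sum of the two translation lengths plus six. Applying ($*$) at $d$ and at $d'$ shows that the whole overlap is near, and we take an edge at its start.

Fix an edge $\ep$ that is near in $T$. Translating by $t$ shows that it is near in some $T'_j$. For each mark $u$ as above, $\ep(u)$ is near in $T$ and in $T'_{k_u}$, so $k_u-j$ is small.

There is a nonhyperbolic point $p$ such that $(d,p)$ is visible in $T$ and $T'_j$. In kind N it is the point of $\ep$. In kind E, Step~1 provides it in $D_\ep$. In kind L we add a new central point at the white end of $\ep$, placing it near $d$ in both frames. The element $t$ is computed from its effect on vertex groups along the axis, so $(p,tp)$ is visible in both frames too.

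Add $(p,tp)$ as a mark with time $j$, and merge its class with those of the marks $u$. Suppose a symmetry of the remaining points acts on this mark as $\phi^s$. Then it extends to the $G$--orbits of the points with this axis, by setting $\alpha(d,p)=\phi^s(d,p)$.

Marks with both ends on the same axis then hold automatically, once $N$ is enlarged. The other marks are replaced as follows. In kind L, small powers of $\phi$ are short, so we replace $d$ by $p$. In kinds E and N we replace $d$ by the point $p_u\in D_{\ep(u)}$ obtained as above. This suffices, because Step~3 makes $\alpha$ agree with $\phi^s$ on every syllable of $(p,tp)$, and hence on $(p,p_u)$.

In this way we remove all hyperbolic points.

\emph{Step 3: kinds E and N.} Replace the suspension by representatives of the $G$--orbits of its white subsuspensions. These have smaller rank. In kind N, syllables are unique, and we replace each mark by its syllables, keeping its class and time.

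In kind E, create a class with time $k$, consisting of bases of the edge groupoids. A mark inside a white groupoid is kept. Any other mark $u$ passes through a black vertex, so $k_u-k$ is tiny by Step~1. That step also shows that its white syllables, chosen in $T$, are visible in $T'_k$. We replace $u$ by these, and merge its class with the new one.

The groupoid $\Pi$ is the amalgam of the vertex groupoids over the edge groupoids. So a solution of the new problem extends equivariantly to $\Pi$, acting as $\phi^s$ on the black groupoids. Condition (ii) is preserved, because the edges of each frame are listable words of small length in the vertex frames, and $s-k$ is small.

After boundedly many repetitions of Steps 1--3, every member of the family is of kind L and has no hyperbolic points.

\emph{Step 4: kind L.} The white subsuspensions are now periodic. Enlarge $N$ so that $\phi^N$ is trivial on them, and round each $k_u$ to a multiple of $N$.

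Let $\Lambda$ be the group of symmetries that preserve each vertex groupoid, are trivial on the edge groupoids, and preserve each white syllable of each mark up to multiplication by the adjacent edge groups. It contains $\phi^N$.

For an interior syllable, the last condition says that a pair of generators of edge groups is fixed up to conjugacy. For a terminal syllable it says that a path is fixed. Choose boundedly many of these conditions that imply the rest and have the same free factor support. Base each chosen pair at a new central point, where it is visible in both frames.

Now apply Proposition~\ref{prop:periodic}. It gives $\alpha_0\in\Lambda$ taking the edges of $T$ to paths visible in $T'$. Its free factor $\cH$ contains all white syllables, since free factors are malnormal. So, modulo elements fixing every mark, $\Lambda$ is generated by symmetries that are short and listable in $T$. Among these we include the elementary twists at the black vertices.

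An element $\alpha\in\Lambda$ changes a mark $u$ by inserting a power of the generator of $F_b$ at each black vertex $b$ that $u$ passes. Let $m_u(\alpha)$ be the vector of these exponents. It is well defined and additive in $\alpha$.

If $\alpha(u)$ and $\beta(u)$ are short in the same frame, then $m_u(\alpha)-m_u(\beta)$ is small, since consecutive axes have small overlap. Hence $m_u$ is small on our generators and on $\phi^N$. Also $m_u(\alpha_0)-m_u(\phi^{k_u})$ is small, since $\alpha_0(u)$ and $\phi^{k_u}(u)$ are both short in $T'$.

Let $m$ be the collection of all the $m_u$. A coordinate of $m(\alpha)$ vanishes exactly when $\alpha$ fixes, up to conjugacy, the pair of generators at the preceding and following black vertices. At the ends of a mark, the corresponding condition is that a path is fixed. By Lemma~\ref{lem:chain}, the lattice $m(\Lambda)$ has bounded rank.

So $m(\Lambda)$ is generated by the images of a tiny number of our generators $\beta_1,\dots,\beta_r$: each new one raises the rank or at least halves the covolume. Choose one time $k_c$ from each class $c$, and consider the equations
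\[\sum_i x_i\,m_u(\beta_i)-y_c\,m_u(\phi^N)=m_u(\phi^{k_c})-m_u(\alpha_0)\qquad(u\in c).\]
They have an integer solution, given by $\alpha_0^{-1}$ and $y_c=-k_c/N$. The coefficients and right sides are small, and the number of unknowns is tiny. The determinant bound for integer solutions \cite{BT} therefore gives a small solution.

We take this solution as advice, and put
\[\alpha=\alpha_0\beta_1^{x_1}\cdots\beta_r^{x_r},\qquad s=k_c+Ny_c.\]
The equations give (i). Composing the listable short maps in this formula, and their inverses, gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the outer classes of $\Phi$ and $\Phi'$ are conjugate. A conjugator identifies their mapping tori with one suspension $G$. The two Cayley trees are frames, on possibly different sets of points.

Let $M$ be the action of $\Phi$ on homology. Some Lefschetz number $1-\operatorname{tr}M^j$ with $1\le j\le n$ is nonzero, since otherwise $M$ would have characteristic polynomial $x^{n-1}(x-1)$. So some $t\in G$ of height $j$ has nonzero fixed point index. It then has a fixed point in each Cayley tree, and is short and listable there. Add the points $G/\langle t\rangle$ to both frames, and delete the original ones.

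Apply Theorem~\ref{thm:marks} with no marks. Restricting $\alpha$ to a vertex group, and reading its source in the first basis and its target in the second, gives $\Psi$ and $\Psi^{-1}$. Since $\alpha$ commutes with $\phi$, this $\Psi$ conjugates the outer classes. The word $w$ is a bounded product of visible paths and of images of such paths under $\alpha$ and $\phi\alpha$. So all three have listable programs.

If $\Phi$ and $\Phi'$ are conjugate in $\Aut(F_n)$, the two stable letters are identified with one element $t$. We take $D=G/\langle t\rangle$, which has a single $F$--orbit, and obtain $w=1$.
\end{proof}

\end{document}
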